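\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dive}{\nabla^{t}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{$L^{p}$-dissipativity as a criterion for the regularity of second order systems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

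\begin{document}
\maketitle

{\small {\bf Abstract.}
Let $\K$ be any compact set of elliptic coefficients. We find the best exponent of integrability for the systems $\dive(\A\nabla u)=0$, $n\geq3$, and $\partial_tu=\dive(\A\nabla u)$, $n\geq2$, when $\A$ runs over the measurable, uniformly elliptic coefficients with values in the cone over $\K$. Both exponents are determined by pointwise conditions of dissipativity. It follows that the De Giorgi--Nash theorem holds in such a class if and only if the systems are simultaneously triangular. For a scalar equation with complex coefficients, the Cialdea--Maz'ya condition for $L^p$-contractivity turns out to be the exact condition for the absence of blow-up in $L^p$, and the known range of exponents for which the semigroup acts on $L^q$ is sharp.}

\smallskip

{\small {\bf R\'esum\'e.}
On d\'etermine le meilleur exposant d'int\'egrabilit\'e des solutions des syst\`emes elliptiques ($n\geq3$) et paraboliques ($n\geq2$) dont les coefficients mesurables prennent leurs valeurs dans un c\^one donn\'e. Cet exposant est fourni par une condition ponctuelle de dissipativit\'e. Le th\'eor\`eme de De Giorgi--Nash vaut dans une telle classe si et seulement si les syst\`emes sont simultan\'ement triangulaires. Pour une \'equation \`a coefficients complexes, la condition de Cialdea--Maz'ya caract\'erise l'absence d'explosion dans $L^p$.}

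\section{Introduction}

Much of the $L^p$-theory of operators with measurable coefficients comes from testing the equation with $|u|^{p-2}u$. For a real scalar equation the resulting form is positive for every $p$, and this is the basis of Moser's proof \cite{moser} of the theorem of De Giorgi \cite{dg1} and Nash \cite{nash}. For a complex matrix $\A$ with symmetric imaginary part, Cialdea and Maz'ya \cite{cm} showed that this positivity, called $L^p$-dissipativity, amounts to
\begin{equation}\label{cm}
|p-2|\,|\lan\Im\A\xi,\xi\ran|\leq2\sqrt{p-1}\,\lan\Re\A\xi,\xi\ran,\qquad\xi\in\R^n .
\end{equation}
A strict version for general matrices, $p$-ellipticity, was introduced in \cite{cd1}. When $p>2$ and $n\geq3$, it implies that weak solutions belong to $L^{np/(n-2)}_{loc}$ (Dindo\v s and Pipher \cite{dp}) and that the semigroup acts on $L^{np/(n-2)}$ (Egert \cite{egert}). Systems are treated in \cite{cmbook,dlp}, and those obeying the maximum principle are described in \cite{km}.

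Unbounded solutions of elliptic systems have been known since \cite{dg2}. For complex equations they were constructed in \cite{mnp} for $n\geq5$ and in \cite{frehse} for $n\geq3$. If nothing but ellipticity is assumed, the exponent $2n/(n-2)$ is optimal \cite{hmm}. So is the exponent $2$ for parabolic equations with coefficients depending on time, by the examples of Mooney \cite{mooney}. These results concern the limiting case $p=2$. For other $p$, the optimality of $p$-ellipticity was shown in \cite{cd2} for the Neumann problem, where the obstruction is an irregular boundary. To our knowledge it has remained open whether dissipativity is only a method of proof, or is also necessary for interior estimates.

In this paper we show that it is necessary, and we do so for arbitrary systems. Fix a compact set $\K$ of constant coefficients satisfying the Legendre condition, and consider all
\[
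\A=\sigma A,\qquad A\in\K\ \text{ a.e.},
\]
where $A$ and $\sigma$ are measurable and the scalar $\sigma$ lies between two positive constants. As in the De Giorgi--Nash theorem, the ratio of these constants is arbitrary. Let $p_1$ be the supremum of the $p$ for which there is a map $\Phi:\R^m\to\R^m$, homogeneous of degree $p-1$, such that
\[
\lan A\xi,D\Phi(u)\xi\ran>0\qquad(A\in\K,\ u\neq0,\ \xi\neq0).
\]
Let $p_0$ be the same supremum when $\Phi$ is required to be a gradient.

In Section \ref{sec:ell} we prove that for $n\geq3$ the critical exponent of integrability of the solutions of $\dive(\A\nabla u)=0$ is exactly
\[
\frac{n}{n-2}\,p_1 .
\]
In Section \ref{sec:par} we prove that for $n\geq2$ the critical exponent for blow-up of the solutions of $\partial_tu=\dive(\A\nabla u)$ is exactly $p_0$. In both cases the singular solution is obtained, through the separation theorem, from the mere absence of a test function. Section \ref{sec:dg} contains the resulting converse of the De Giorgi--Nash theorem: all the solutions are locally bounded only if the systems are triangular.

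Section \ref{sec:complex} is devoted to complex equations. Let $A$ be a constant elliptic matrix with symmetric imaginary part. The evolution defined by
\[
\partial_tu=\dive(\sigma(x,t)A\nabla u)
\]
is bounded in $L^p$ for every $\sigma$ if and only if $A$ satisfies \eqref{cm}. Finally we show that the exponent $np/(n-2)$ of \cite{dp,egert} is sharp for every $p>2$, even for isotropic equations.

\section{Preliminaries}

Functions take values in $\R^m$, $\dive$ is the divergence, $B_R$ is the ball of radius $R$ about the origin, and $Q=(-1/2,1/2)^n$. A coefficient is an array $A=(A^{hk})_{h,k=1}^n$ of real $m\times m$ matrices. For $m\times n$ matrices $\xi,\eta$ with columns $\xi_k,\eta_h$ we put $\lan A\xi,\eta\ran=\sum\lan A^{hk}\xi_k,\eta_h\ran$. Throughout, $\K$ is a nonempty compact set of coefficients such that, for some $\lambda,\Lambda>0$,
\begin{equation}\label{ell}
\lan A\xi,\xi\ran\geq\lambda|\xi|^2,\qquad|A\xi|\leq\Lambda|\xi|\qquad(A\in\K).
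\end{equation}
A function $\A$ of $x$, or of $(x,t)$, is \emph{admissible} if $\A=\sigma A$, where $A$ is measurable with values in $\K$, $\sigma>0$, and $\sigma,1/\sigma\in L^\infty$.

\begin{definition}
Let $p>2$. The set $\K$ is \emph{$p$-monotone} if there is $\Phi\in C^1(\R^m,\R^m)$, positively homogeneous of degree $p-1$, such that
\begin{equation}\label{strict}
\lan A\xi,D\Phi(u)\xi\ran>0\qquad(A\in\K,\ u\neq0,\ \xi\neq0).
\end{equation}
It is \emph{$p$-dissipative} if $\Phi$ can be taken to be a gradient. The suprema of such $p$ are denoted by $p_1(\K)$ and $p_0(\K)$ respectively.
\end{definition}

The choice $\Phi=|u|^{p-2}u$ shows that $2<p_0\leq p_1$, and that $p_0=\infty$ if $m=1$.

\begin{definition}
The set $\K$ is \emph{reducible} if $\R^m=Z\oplus U$, where $Z$ and $U$ are nonzero subspaces and $\lan A^{hk}u,z\ran=0$ for all $u\in U$, $z\in Z$, $A\in\K$ and all $h,k$. It is \emph{orthogonally reducible} if one can take $Z=U^\perp$.
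\end{definition}

We also need the closed convex cone of $m\times m$ matrices
\[
\Cone=\{N:\ \lan A\xi,N\xi\ran\geq0\ \text{ for all $A\in\K$ and all $\xi$}\}.
\]

Every statement of this section has a \emph{gradient version}. In it all the maps are gradients, and ``monotone'', ``reducible'' and $p_1$ are replaced by ``dissipative'', ``orthogonally reducible'' and $p_0$. The proofs cover both versions.

The first lemma concerns the Yosida approximation. Its second part is in the spirit of \cite{kovalev}.

\begin{lemma}\label{l:yos}
Let $\Psi\in C^1(\R^m,\R^m)$, $\Psi(0)=0$, and $D\Psi\in\Cone$ everywhere.

{\rm(i)} The map $\id+\Psi$ is a diffeomorphism of $\R^m$. Its inverse $G$ and the map $Y=\id-G=\Psi\circ G$ have Lipschitz constants at most $L=1+\Lambda/\lambda$, and $DY\in\Cone$.

{\rm(ii)} If $m\geq2$ and $\K$ is not reducible, there is $\kappa$, depending only on $\K$, such that
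\begin{equation}\label{qs}
|\Psi(z)|\leq\kappa|\Psi(y)|\qquad\text{whenever }|z|\leq2|y|.
\end{equation}
\end{lemma}

\begin{proof}
(i) For $N\in\Cone$ we have $\lambda|\xi|^2\leq\lan A\xi,(I+N)\xi\ran$, whence $\|(I+N)^{-1}\|\leq\Lambda/\lambda$. Hadamard's global inverse function theorem gives the existence of $G$, and the Lipschitz bounds follow. Moreover $DY=N(I+N)^{-1}$ with $N=D\Psi(G)$. Writing $\xi=(I+N)\eta$, we get
\[
\lan A\xi,DY\xi\ran=\lan A\eta,N\eta\ran+\lan AN\eta,N\eta\ran\geq0 .
\]
If $D\Psi$ is symmetric, so are $DG$ and $DY$.

(ii) Suppose that $N\in\Cone$ is singular and nonzero. Let $U$ be its kernel and $Z$ its range. If the columns of $\xi$ lie in $U$, then $\lan A(s\xi+\eta),N\eta\ran\geq0$ for all real $s$, so $\lan A\xi,N\eta\ran=0$ for every $\eta$. By \eqref{ell}, $U\cap Z=\{0\}$. Thus $\K$ is reducible, and orthogonally so if $N$ is symmetric.

Under our hypothesis, compactness therefore gives $\|N\|\,\|N^{-1}\|\leq K$ for all nonzero $N\in\Cone$ (all symmetric ones, in the gradient version). Hence the diffeomorphisms $\id+s\Psi$, $s>0$, are uniformly quasiconformal. A quasiconformal map of $\R^m$ onto itself, $m\geq2$, is quasisymmetric, quantitatively \cite[Chapter 11]{heinonen}. So these maps satisfy \eqref{qs} with $\kappa=\kappa(m,K)$. Divide by $s$ and let $s\to\infty$.
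\end{proof}

The next lemma shows that a map which grows fast over a long range of scales can be made homogeneous.

\begin{lemma}\label{l:growth}
Let $r>2$ and suppose that $\K$ is not $r$-monotone. Let $\Psi$ be as in Lemma \ref{l:yos} and satisfy \eqref{qs} for some $\kappa$. Then $\beta(R)=\max_{|u|\leq R}|\Psi(u)|$ satisfies
\[
\beta(R)\leq CR^{r-1}\beta(1)\qquad(R\geq1),
\]
where $C$ depends only on $\K$, $r$ and $\kappa$.
\end{lemma}

\begin{proof}
We may assume $\beta(R)>0$. Multiplying $\Psi$ by a positive number, we arrange that $\beta(R)=MR$, where $M$ is a large constant to be chosen. Put $T=MR/(3\kappa L)$, and let $M$ be so large that $T\geq2$.

If $|G(u)|\geq R$, then $MR\leq\kappa|\Psi(G(u))|\leq\kappa L|u|$. Using this fact, and then \eqref{qs} repeatedly, we find
\begin{equation}\label{GY}
|G|\leq R\ \text{ on }B_{2T},\qquad|Y|\leq\beta(2L)\leq C\beta(1)\ \text{ on }B_2 .
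\end{equation}

Fix $\chi\in C_0^\infty(B_2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_1$. Put $\chi_T(u)=\chi(u/T)$ and
\[
W=\id-\chi_TG-\chi Y .
\]
In the gradient version we take instead $W=\id-\nabla(\chi_Tg+\chi y)$, where $g$ and $y$ are the potentials of $G$ and $Y$ vanishing at $0$. In both cases $W=0$ on $B_1$, $W=\id$ outside $B_{2T}$, and by \eqref{GY}
\[
DW=(1-\chi_T)I+(\chi_T-\chi)DY+E,
\]
where
\[
\|E(u)\|\leq C\beta(1)\mathbf 1_{\{1\leq|u|\leq2\}}+CM^{-1}\mathbf 1_{\{T\leq|u|\leq2T\}}
\]
with $C$ independent of $M$. The map
\[
\Phi(u)=\int_0^\infty t^{-r}W(tu)\,dt
\]
is of class $C^1$ and homogeneous of degree $r-1$. Since $\chi_T\geq\chi$ and $DY\in\Cone$, for $|u|=|\xi|=1$ and $A\in\K$ we have
\[
\lan A\xi,D\Phi(u)\xi\ran\geq\frac{\lambda}{r-2}(2T)^{2-r}-CM^{-1}T^{2-r}-C\beta(1).
\]
Fix $M$ so that the second term is at most half the first. The right-hand side cannot be positive, because $\K$ is not $r$-monotone. Hence $\beta(1)\geq cT^{2-r}\geq c'R^{1-r}\beta(R)$.
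\end{proof}

\begin{corollary}\label{c:int}
The set $\K$ is $r$-monotone for every $r\in(2,p_1)$. If $m\geq2$ and $\K$ is not reducible, then $p_1<\infty$.
\end{corollary}

\begin{proof}
Let $\Phi$ have degree $p-1$ and satisfy \eqref{strict}. Then $(p-1)\Phi(u)=D\Phi(u)u\neq0$ for $u\neq0$, so $\Phi$ satisfies \eqref{qs} with some constant. Lemma \ref{l:growth} shows that $\K$ is $r$-monotone for $2<r<p$. Under the additional hypothesis, Lemma \ref{l:yos}(ii) gives $2^{p-1}\leq\kappa(\K)$.
\end{proof}

A substitution $u=Pv$ with $P$ invertible replaces $A^{hk}$ by $P^tA^{hk}P$ and $\Phi$ by $P^{-1}\Phi(P\,\cdot)$. It changes neither $p_1$ nor the elliptic problem. If $P$ is orthogonal, it changes neither $p_0$ nor the parabolic problem. So for a reducible $\K$ we may assume that $u=(u',u'')$ and
\begin{equation}\label{tri}
A\xi=(A'\xi',\ B\xi'+A''\xi'')\qquad(A\in\K).
\end{equation}
The blocks $A'$ and $A''$ form compact sets $\K'$ and $\K''$ satisfying \eqref{ell}.

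\begin{lemma}\label{l:red}
If \eqref{tri} holds, then $p_1(\K)\geq\min\{p_1(\K'),p_1(\K'')\}$.
\end{lemma}

\begin{proof}
Let $p>2$ be smaller than the minimum. Corollary \ref{c:int} provides maps $\Phi'$ and $\Phi''$ of degree $p-1$ for $\K'$ and $\K''$. All the estimates below are made for $|u|=1$.

Put $\Theta=|u|^{p-2}u+C_0(0,\Phi''(u''))$. If $\xi'=0$ and $C_0$ is large, then
\[
\lan A\xi,D\Theta\,\xi\ran\geq(\lambda-C|u''|^2+cC_0|u''|^{p-2})|\xi''|^2\geq\tfrac\lambda2|\xi''|^2 .
\]
Hence there is $C_1>0$ such that $\lan A\xi,D\Theta\,\xi\ran\geq\frac\lambda4|\xi''|^2-C_1|\xi'|^2$ for all $\xi$.

Next take $g\in C_0^\infty(B_1)$ with $g(y)=|y|^2/2$ for $|y|\leq1/2$. For $0<\delta<1$ let
\[
F_\delta(u)=\delta^2|u''|^pg(y),\qquad y=u'/(\delta|u''|),
\]
with $F_\delta=0$ when $u''=0$. Then $D^2F_\delta=\operatorname{diag}(D^2g(y),0)+O(\delta)$. We have $D^2g(y)=I$ unless $|u'|\geq\delta/3$. So, for large $C_\delta$, the map $\Xi=\nabla F_\delta+C_\delta(\Phi'(u'),0)$ satisfies
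\[
\lan A\xi,D\Xi\,\xi\ran\geq\lambda|\xi'|^2-C_2\delta|\xi|^2,
\]
with $C_2$ independent of $\delta$. For small $\delta$, the map $\Theta+2C_1\lambda^{-1}\Xi$ satisfies \eqref{strict}.
\end{proof}

\begin{remark}\label{r:lift}
The singular solutions constructed below have coefficients with finitely many values. Such a coefficient for $\K'$ or $\K''$ is a block of an admissible coefficient for $\K$, again with finitely many values. A solution $u''$ for the second block gives the solution $(0,u'')$ of the full system. A solution $u'$ for the first block gives a solution $(u',u'')$, where $u''$ solves the remaining equations with zero boundary or initial data. By Lemma \ref{l:red} and induction on $m$, it is therefore enough to construct singular solutions when $m\geq2$ and $\K$ is not reducible (not orthogonally reducible, in the parabolic case).
\end{remark}

\section{The system $\dive(\A\nabla u)=0$}\label{sec:ell}

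In this section $n\geq3$. We first find a singular solution on a self-similar electrical network. We then realize the network by a medium of high contrast, an idea familiar in homogenization (see, e.g., \cite{cs}).

A \emph{device} consists of a coefficient $A\in\K$ and finitely many, at least two, disjoint closed $(n-1)$-dimensional cubes $\Gamma_i$ in the interiors of the faces of $Q$. We call the $\Gamma_i$ terminals. Given \emph{potentials} $u_i\in\R^m$, the Lax--Milgram lemma yields a unique $w\in H^1(Q)$ with $w=u_i$ on $\Gamma_i$, and unique \emph{currents} $J_i\in\R^m$, such that
\begin{equation}\label{dev}
\int_Q\lan A\nabla w,\nabla\varphi\ran\,dx=\sum_i\lan J_i,\varphi_i\ran
\end{equation}
for every $\varphi\in H^1(Q)$ having constant values $\varphi_i$ on the terminals. The currents are linear in the potentials and do not change if the same vector is added to all of them. Moreover $\sum J_i=0$, and $\sum\lan J_i,u_i\ran>0$ unless the potentials are all equal.

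\begin{lemma}\label{l:dev}
If $\Psi\in C^1(\R^m,\R^m)$ and
\begin{equation}\label{mon}
\sum_i\lan J_i,\Psi(u_i)\ran\geq0
\end{equation}
for all devices and all potentials, then $D\Psi\in\Cone$ everywhere.
\end{lemma}

\begin{proof}
Fix $A$, $\xi$ and $u$, and put $N=D\Psi(u)$. Divide the faces of $Q$ into cubes of side $h$ with centres $x_i$, and let $\Gamma_i$ be the concentric cubes of side $h/4$. Let $w_h$ and $J_i$ correspond to the potentials $\xi x_i$. Applying \eqref{mon} to the potentials $u+\e\xi x_i$ and letting $\e\to0$, we get $\sum\lan J_i,N\xi x_i\ran\geq0$.

Take a smooth $\chi$ supported in $\{|y|_\infty<1/4\}$ and equal to $1$ for $|y|_\infty\leq1/8$. The maps
\[
X_h(x)=x-\sum_i\chi\big((x-x_i)/h\big)(x-x_i)
\]
equal $x_i$ on $\Gamma_i$, are uniformly Lipschitz, and tend to the identity in $H^1(Q)$ as $h\to0$. The function $v_h=w_h-\xi X_h$ vanishes on the terminals, so $\|\nabla v_h\|_2\leq C$ by \eqref{dev}. The Poincar\'e and trace inequalities in the cubes of side $h$ adjacent to $\partial Q$ give $\int_{\partial Q}|v_h|^2\leq Ch$. By the divergence theorem, $\int_Q\nabla w_h\,dx\to\xi$. Therefore
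\[
0\leq\sum_i\lan J_i,N\xi x_i\ran=\int_Q\lan A\nabla w_h,N\xi\nabla X_h\ran\,dx\longrightarrow\lan A\xi,N\xi\ran .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:net}
Let $m\geq2$, let $\K$ be not reducible, and let $p>p_1$. There are finitely many devices, numbers $c_j>0$, and nonzero potentials $u_{ji}$ for the $j$-th device, not all equal for any fixed $j$, whose currents $J_{ji}$ satisfy
\begin{equation}\label{kirch}
\sum_jc_j\sum_i\lan J_{ji},\Phi(u_{ji})\ran=0
\end{equation}
for every $\Phi:\R^m\setminus\{0\}\to\R^m$ such that
\begin{equation}\label{hom}
\Phi(2u)=2^{p-1}\Phi(u).
\end{equation}
\end{lemma}

\begin{proof}
Suppose the contrary. Let $S$ be a finite subset of $\Sigma=\{1\leq|u|<2\}$ containing the coordinate vectors $\pm e_\alpha$. The maps on $2^{\Z}S$ satisfying \eqref{hom} form a finite-dimensional space. Each device with nonconstant potentials in $2^\Z S$ defines the functional $\sum\lan J_i,\Phi(u_i)\ran$ on this space. By assumption, $0$ is not in the convex hull of these functionals. Hence there is $\Phi_S$, with $\max_S|\Phi_S|=1$, on which all of them are nonnegative.

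For a fixed device with two terminals, $J_1=-J_2=M(u_1-u_2)$ with an invertible matrix $M$. Thus $V=M^t\Phi_S$ is monotone:
\begin{equation}\label{monot}
\lan V(y)-V(x),y-x\ran\geq0 .
\end{equation}
Fix $l$ with $2^l\geq3\sqrt m$. Given $x\in S$, choose $y=\pm2^le_\alpha$ such that $\lan V(x),y\ran\geq3|V(x)|$. Then \eqref{monot} gives $|V(x)|\leq(2^l+2)|V(y)|$. It follows that $\max|\Phi_S(\pm e_\alpha)|\geq c>0$, with $c$ independent of $S$.

Extend $\Phi_S$ by zero to $\Sigma$. By Tychonoff's theorem the net $(\Phi_S)$ has a pointwise cluster point $\Phi$, which we extend by \eqref{hom} and $\Phi(0)=0$. This map is locally bounded, is not identically zero, and satisfies \eqref{mon} for all nonzero potentials. The map $M^t\Phi$ is monotone on $\R^m$, hence continuous almost everywhere (see \cite{aa}) and measurable. By \eqref{monot} it is nonzero on an open half-space.

Let $\phi\geq0$ be a mollifier and $\Psi=\Phi*\phi-(\Phi*\phi)(0)$. Since the currents are invariant under translations, $\Psi$ satisfies \eqref{mon}. By Lemmas \ref{l:dev}, \ref{l:yos}(ii) and \ref{l:growth}, $\Psi(u)=O(|u|^{r-1})$ at infinity for any $r\in(p_1,p)$. But $2^{-k(p-1)}\Psi(2^ku)\to\Phi(u)$ almost everywhere as $k\to\infty$. So $\Phi=0$ almost everywhere, a contradiction.
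\end{proof}

\begin{theorem}\label{t:ell}
Let $n\geq3$ and $2<p\leq\infty$. The $H^1_{loc}$ solutions of
\begin{equation}\label{E}
\dive(\A\nabla u)=0
\end{equation}
belong to $L^q_{loc}$ for every admissible $\A$ and every $q<np/(n-2)$ if and only if $p\leq p_1(\K)$.
\end{theorem}

\begin{proof}
\textit{Sufficiency.} This is Moser's argument. Let $\K$ be $r$-monotone, with the map $\Phi$. It is enough to show that a solution $u\in H^1(B_3)$ belongs to $L^{nr/(n-2)}(B_1)$. We have
\[
\lan\A\xi,D\Phi(v)\xi\ran\geq c|v|^{r-2}|\xi|^2\qquad(v\in\R^m).
\]
This inequality and the bounds of ellipticity are preserved when $\A$ is mollified. The solutions of the mollified systems with the boundary values of $u$ are smooth in $B_3$ and tend to $u$ in $H^1(B_3)$. So we only need an a priori estimate.

Testing with $\eta^2\Phi(u)$, where $\eta$ is a cut-off function, we get
\[
\int\eta^2|u|^{r-2}|\nabla u|^2dx\leq C\int|\nabla\eta|^2|u|^rdx .
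\]
Sobolev's inequality for $\eta|u|^{r/2}$ gives
\[
\|u\|_{L^{nr/(n-2)}(B_s)}\leq C(t-s)^{-2/r}\|u\|_{L^r(B_t)},\qquad1\leq s<t\leq2 .
\]
We interpolate $L^r$ between $L^2$ and $L^{nr/(n-2)}$ and absorb the higher norm by the usual iteration over the radii \cite[Chapter V]{giaq}. This yields $\|u\|_{L^{nr/(n-2)}(B_1)}\leq C\|u\|_{L^2(B_2)}$.

\textit{Necessity.} It suffices to prove the following: if $p_1<p<\infty$ and $q>np/(n-2)$, there are an admissible $\A$ with finitely many values and a solution $u\in H^1(B_1)$ which is not in $L^q$ near the origin. By Remark \ref{r:lift} we may assume that Lemma \ref{l:net} applies. Define $\rho$ by
\[
\rho^{n-2}=2^{-p}.
\]

We begin with the geometry. In the shell $\Omega=\{\rho<|x|<1\}$ place disjoint closed cubes $Q_j$ of side $h$, parallel to $Q$, one for each device. Give $Q_j$ the corresponding terminals $\Gamma_{ji}$. To the terminal $\rho^k\Gamma_{ji}$ of the cube $\rho^kQ_j$, $k\in\Z$, attach the label $2^ku_{ji}$. Each label $v$ occurs finitely many times. We join the terminals labelled $v$ by a \emph{connector} $W_v$. This is a bounded domain made of a small ball and of thin tubes which end in right prisms over these terminals. We require that:
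\begin{itemize}
\item $W_{2v}=\rho W_v$;
\item the closures $\overline W_v$ are pairwise disjoint, avoid the origin, and meet the cubes only in the terminals labelled $v$;
\item the interior $\mathcal O$ of the union of the cubes and the connectors has Lipschitz boundary in $\R^n\setminus\{0\}$.
\end{itemize}
This is possible because the compact manifold $(\R^n\setminus\{0\})/\rho^\Z$ has dimension at least $3$. In it, the finitely many arcs along which the tubes run can be made simple and disjoint by a small perturbation.

Let $A_j$ be the coefficient of the $j$-th device, and fix $A_0\in\K$. Put $\A_\e=\e^{-1}A_0$ on the connectors, $\A_\e=c_jh^{2-n}A_j$ on the cubes $\rho^kQ_j$, and $\A_\e=\e A_0$ elsewhere. This coefficient is admissible and invariant under $x\mapsto\rho x$.

Choose a smooth real function $\tau$ on $\R^n\setminus\{0\}$ which is constant on each connector and satisfies $\tau(\rho x)=\tau(x)+1$. It is obtained by modifying $\log|x|/\log\rho$ near the connectors. Let $\HH$ be the space of $f\in H^1_{loc}(\R^n\setminus\{0\},\C^m)$ with $f(\rho x)=f(x)$, with the norm of $H^1(\Omega)$. Put $\gamma=p\log2$. For $\zeta\in\C$ define the sesquilinear form
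\[
a_\e^\zeta(f,g)=\int_\Omega e^{\gamma\tau}\big\lan\A_\e(\nabla f+\zeta f\otimes\nabla\tau),\ \nabla g+(\gamma-\bar\zeta)\,g\otimes\nabla\tau\big\ran\,dx .
\]
If $a_\e^\zeta(f,\cdot)=0$, then $u=e^{\zeta\tau}f$ solves $\dive(\A_\e\nabla u)=0$ in $\R^n\setminus\{0\}$. Indeed, the integrand times $dx$ is invariant under $x\mapsto\rho x$. So if $\psi$ is a test function and $g$ is the sum of the dilates of $e^{(\bar\zeta-\gamma)\tau}\psi$, then $a_\e^\zeta(f,g)=\int\lan\A_\e\nabla u,\nabla\psi\ran\,dx$. We shall find such an $f\neq0$ with $\zeta$ close to $\zeta_0=\log2$.

Split the form according to the three regions:
\[
a_\e^\zeta=\e^{-1}b_1+b_2^\zeta+\e\,b_3^\zeta .
\]
Let $\HH'$ consist of the functions which are constant on each connector, and $\HH''$ of those which vanish on $\mathcal O$. Write $\HH=\HH_1\oplus\HH_2\oplus\HH_3$, where $\HH_1=\HH\ominus\HH'$, $\HH_2=\HH'\ominus\HH''$ and $\HH_3=\HH''$. The form $b_1$ vanishes when either argument is in $\HH'$, and $b_2^\zeta$ vanishes when either argument is in $\HH''$. Therefore
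\begin{equation}\label{resc}
a_\e^\zeta(f,\e g_1+g_2+\e^{-1}g_3)=b_1(f_1,g_1)+b_2^\zeta(f_1+f_2,g_2)+b_3^\zeta(f,g_3)+O(\e)\|f\|\,\|g\|,
\end{equation}
locally uniformly in $\zeta$. Let $T_\e(\zeta)$ be the operator on $\HH$ defined by the left-hand side. It is holomorphic in $\zeta$ and tends in norm to a block triangular operator $T_0(\zeta)$.

Let us examine the diagonal blocks. By the extension theorem for Lipschitz domains, the norm of $\HH_1$ is equivalent to the $L^2$ norm of the gradient on the connectors. Likewise the norm of $\HH_2$ is equivalent to the $H^1$ norm on $\mathcal O$. Both norms are taken over one period. Hence the first block is invertible. The other two satisfy G\aa rding's inequality and are Fredholm of index zero.

Let $u_0$ be the function on $\mathcal O$ which equals $v$ on $W_v$ and solves \eqref{dev}, rescaled, in each cube. Identity \eqref{kirch} says precisely that the total current entering each connector is zero. So $e^{-\zeta_0\tau}u_0$ defines a nonzero element of the kernel of the second block at $\zeta_0$. That block is then not surjective, and $T_0(\zeta_0)$ is not invertible.

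Every component of $\mathcal O$ contains infinitely many cubes. Otherwise, testing with $u_0$ on that component, we would find $u_0$ constant there, contrary to the choice of the potentials. Thus each component contains two dilates of the same cube, and is invariant under some $x\mapsto\rho^kx$, $k\neq0$.

Now let $\zeta=\gamma/2$. Then $\Re b_2^\zeta(f,f)$ and $\Re b_3^\zeta(f,f)$ dominate the Dirichlet integrals of $u=e^{\gamma\tau/2}f$ over the respective regions. If $f$ is in the kernel of the second block, $u$ is constant on each component of $\mathcal O$. Since $u(\rho^kx)=2^{kp/2}u(x)$, it vanishes on $\mathcal O$, and $f=0$. If $f$ is in the kernel of the third block, then $\nabla u=0$ everywhere, and again $f=0$. By the analytic Fredholm theorem, $T_0(\zeta)$ is invertible outside a discrete set.

Take an arbitrarily small disc centred at $\zeta_0$, on whose boundary $T_0$ is invertible. For small $\e$ we have $\|T_\e(\zeta)^{-1}\|\leq C$ on the boundary. If $T_\e$ were invertible in the whole disc, the maximum principle would give $\|T_\e(\zeta_0)^{-1}\|\leq C$. For small $\e$ this would make $T_0(\zeta_0)$ invertible. Hence there are $\e>0$ and $\zeta$ in the disc for which the operator of $a_\e^\zeta$ is not invertible. Being Fredholm of index zero, it has a nontrivial kernel.

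We have obtained a solution $u\neq0$ in $\R^n\setminus\{0\}$ with $u(\rho x)=zu(x)$, where $z$ is as close to $2$ as we wish. On the shell $\rho^k\Omega$,
\[
\int|\nabla u|^2dx=c\,(|z|^22^{-p})^k,\qquad\int|u|^qdx=c'\,(|z|^q2^{-np/(n-2)})^k,\qquad c'>0 .
\]
Since $p>2$ and $q>np/(n-2)$, we get $u\in H^1(B_1)$ and $u\notin L^q$ near $0$. A point has zero capacity, so \eqref{E} holds in $B_1$. The real or the imaginary part of $u$ is the required solution.
\end{proof}

\section{Coefficients depending on time}\label{sec:par}

In this section $n\geq2$, and we consider the Cauchy problem
\begin{equation}\label{P}
\partial_tu=\dive(\A(x,t)\nabla u)\ \text{ in }\R^n\times(0,1),\qquad u(0)=u_0 .
\end{equation}
For $u_0\in L^2$ it has a unique solution in $L^2(0,1;H^1)\cap C([0,1];L^2)$. We shall treat the coefficient as a control.

Given a Lipschitz domain $D\subset Q$ and $A\in\K$, let $S_t^{D,A}$ be the following contraction semigroup. On $D$ it is generated by the form $\int_D\lan A\nabla f,\nabla g\ran\,dx$ with domain $H^1(D)$, and outside $D$ it is the identity. For $f,g\in H^1(Q)$ we have \cite[Lemma 1.56]{ouhabaz}
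\begin{equation}\label{deriv}
\lim_{t\to0}\frac1t\int_Q\lan f-S_t^{Q,A}f,g\ran\,dx=\int_Q\lan A\nabla f,\nabla g\ran\,dx .
\end{equation}
We say that $g\in L^2(Q)$ is \emph{reachable} from $f\in L^2(Q)$ if it is an $L^2$ limit of images of $f$ under finite products of the operators $S_t^{D,A}$. This relation is transitive.

\begin{lemma}\label{l:swap}
The following functions are reachable from $f$:

{\rm(i)} the function obtained by replacing $f$, on a set $E\subset Q$ of positive measure, by its mean value over $E$;

{\rm(ii)} if $f$ is a simple function, any function with the same distribution as $f$.
\end{lemma}

\begin{proof}
(i) If $E$ is a Lipschitz domain, let $t\to\infty$ in $S_t^{E,A}f$. Since $n\geq2$, every measurable set can be approximated in measure by Lipschitz domains, consisting of small cubes joined by thin tubes.

(ii) A rearrangement of a simple function is a finite product of exchanges of two disjoint sets $E,E'$ of equal measure, on each of which the function is constant. We perform an exchange by the counterflow principle (cf.\ \cite{mp}). Split $E$ and $E'$ into $N$ parts $E_i$ and $E_j'$ of equal measure, and average over $E_i\cup E_j'$ for all $(i,j)$ in lexicographic order.

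By linearity we may suppose that the initial values are $1$ on $E$ and $0$ on $E'$. The mass starting in $E_i$ then performs a random walk from $(i,1)$, in which each step increases one of the two indices with probability $1/2$. It ends in $E$ only if the second index is increased $N$ times before the first is increased $N-i+1$ times. For any $\delta>0$, this probability tends to zero as $N\to\infty$, uniformly for $i\geq\delta N$. Hence a final averaging over $E$ and over $E'$ gives values tending to $0$ and $1$.
\end{proof}

We may now work with distributions, that is, with nonnegative measures of finite support in $\R^m$. Let $\Pi_k$ be the averaging over the partition of $Q$ into $k^n$ equal cubes. A \emph{move} is a pair $(\mu,\mu')$ of one of two kinds:
\begin{itemize}
\item[(a)] $\mu'$ has the same mass as $\mu$ and is concentrated at the barycentre of $\mu$;
\item[(b)] $\mu$ and $\mu'$ are the distributions of $f=\Pi_kf$ and of $\Pi_kS_t^{Q,A}f$, multiplied by the same $s>0$.
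\end{itemize}
A move may be applied to any $\nu\geq\mu$, and gives $\nu-\mu+\mu'$. We write $\nu\succ\nu'$ if finitely many moves turn $\nu$ into a measure $\geq\nu'$. This relation is transitive and is preserved by sums, positive multiples and translations.

By Lemma \ref{l:swap}, each move can be carried out on a simple function on $Q$. For (b), one first rearranges the function so that it is a scaled copy of $f$ on a cube of volume $s$.

The next lemma uses two ideas from thermodynamics: the construction of an entropy by separation \cite{fl}, and the removal of a catalyst by using a small amount of it many times \cite{ly}.

\begin{lemma}\label{l:amp}
Let $m\geq2$, let $\K$ be not orthogonally reducible, and let $r>p_0$. For every unit vector $e\in\R^m$ there is $c>0$ such that
\[
\delta_0+\delta_e\succ cR^{-r}(\delta_0+\delta_{Re})\qquad\text{for all }R\geq1 .
\]
\end{lemma}

\begin{proof}
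Put $\nu_0=\delta_0+\delta_e$. Let $\mathcal E$ be the set of $u$ such that $\nu_0\succ c_u\delta_u$ for some $c_u>0$. We first show that $\mathcal E=\R^m$.

From $\nu_0$ one can obtain a small multiple of any measure with finite support in $\mathcal E$. So $\mathcal E$ is convex. It is also invariant, in the following sense: if $f=\Pi_kf$ takes its values in $\mathcal E$, so does $\Pi_kS_t^{Q,A}f$. Invariance passes to translates, scalar multiples, intersections, increasing unions and closures. Hence it passes to the tangent cones of $\overline{\mathcal E}$.

Suppose that $\mathcal E\neq\R^m$. If $\mathcal E$ has empty interior, the tangent cone at a relatively interior point is a proper subspace containing $e$. Otherwise the tangent cone at a smooth boundary point is a half-space, and its boundary hyperplane is invariant too. In both cases there is an invariant subspace $U\neq\{0\},\R^m$. Letting $k\to\infty$, we see that $S_t^{Q,A}$ preserves the $U$-valued functions. Apply \eqref{deriv} to linear functions $f$ and $g$ with values in $U$ and $U^\perp$. We find that $\K$ is orthogonally reducible, which was excluded.

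In the vector space of signed measures of finite support, consider the convex cone
\[
\mathcal M=\{\nu'-\nu:\ \nu\succ\nu'\}.
\]
It contains $-\delta_u$ and $-\nu_0\pm c_u\delta_u$ for every $u$, so $-\nu_0$ is an algebraically interior point. Let $\nu_1=s(\delta_0+\delta_{Re})$ with $s>0$, and suppose that $\nu_1-\nu_0\notin\mathcal M$. The Hahn--Banach theorem gives a function $F:\R^m\to\R$ such that
\begin{equation}\label{sep}
\int F\,d\nu'\leq\int F\,d\nu\ \text{ if }\nu\succ\nu',\qquad1=\int F\,d\nu_0\leq\int F\,d\nu_1 .
\end{equation}
We have $0\leq F(u)\leq1/c_u$, and $F$ is convex because of the moves (a). Hence $F$ is bounded on $B_3$ by a constant independent of $R$ and $s$.

Let $\tilde F=F*\phi\geq F$, where $\phi\geq0$ is an even mollifier supported in $B_1$. Let $f$ be affine. Applying the moves (b) to the translates of $\Pi_kf$, and using Fatou's lemma as $k\to\infty$, we get $\int_Q\tilde F(S_t^{Q,A}f)\,dx\leq\int_Q\tilde F(f)\,dx$. By convexity,
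\[
\int_Q\lan f-S_t^{Q,A}f,\nabla\tilde F(f)\ran\,dx\geq0 .
\]
Take $f=u+\e\xi x$, use \eqref{deriv}, divide by $\e^2$ and let $\e\to0$. This shows that $D^2\tilde F(u)\in\Cone$.

The gradient versions of Lemmas \ref{l:yos}(ii) and \ref{l:growth}, applied to $\nabla\tilde F-\nabla\tilde F(0)$, now give $F(0)+F(Re)\leq C_0R^r$ with $C_0$ independent of $R$ and $s$. For $s=R^{-r}/(2C_0)$ this contradicts \eqref{sep}.

So for this $s$ we have $\nu_1-\nu_0=\nu'-\nu$ with $\nu\succ\nu'$. Hence $\nu_0+\nu\succ\nu_1+\nu$. Dividing this relation by $N$ and using it $N$ times, we obtain $\nu_0+\nu/N\succ\nu_1$. For large $N$ we also have $\nu_0\succ\nu/N$, because $\mathcal E=\R^m$. Thus $2\nu_0\succ\nu_1$.
\end{proof}

\begin{theorem}\label{t:par}
Let $n\geq2$ and $2<p\leq\infty$. The solutions of \eqref{P} satisfy
\[
\sup_{0<t<1}\|u(t)\|_q<\infty
\]
for every admissible $\A$, every $u_0\in C_0^\infty$ and every $q\in[2,p)$ if and only if $p\leq p_0(\K)$. In that case $\|u(t)\|_q\leq C\|u_0\|_q$, where $C$ depends only on $\K$ and $q$.
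\end{theorem}

\begin{proof}
\textit{Sufficiency.} Let $\K$ be $r$-dissipative, $r>q$, with $\Phi=\nabla F$ and $F(0)=0$. For $u\neq0$ the symmetric matrix $D\Phi(u)+sI$ is invertible for all $s\geq0$. So $F$ is convex and comparable to $|u|^r$. The functions
\[
F_\e(u)=\min_v\big\{F(v)+|u-v|^2/(2\e)\big\}
\]
increase to $F$ as $\e\to0$, and $\nabla F_\e=\Phi\circ(\id+\e\Phi)^{-1}$. By Lemma \ref{l:yos}(i), $D^2F_\e$ is bounded and belongs to $\Cone$. Hence
\[
\frac{d}{dt}\int F_\e(u)\,dx=-\int\lan\A\nabla u,D^2F_\e(u)\nabla u\ran\,dx\leq0 .
\]
Letting $\e\to0$, we get
\begin{equation}\label{entropy}
\int F(u(t))\,dx\leq\int F(u_0)\,dx .
\end{equation}
Interpolation between $L^2$ and $L^r$ gives the estimate.

\textit{Necessity.} Let $p_0<r<q$. We construct an admissible $\A$ with finitely many values, and $u_0\in C_0^\infty$, for which $\|u(t)\|_{L^q(Q)}$ is unbounded. By Remark \ref{r:lift} we may assume that Lemma \ref{l:amp} applies.

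Let $X=L^2(\R^n,w\,dx)$, where $w(x)=\exp(-(|x|_\infty-1/2)_+)$. Consider the coefficient equal to $A$ on a Lipschitz domain $D\subset Q$ and to $\e A$ elsewhere. It generates an analytic semigroup on $X$, which maps $X$ into the weighted space $H^1$. Since $w=1$ on $D$, these semigroups are bounded on $X$ uniformly for $\e\leq1$ and bounded $t$.

As $\e\to0$ they converge strongly to $S_t^{D,A}$. To see this, note that $H^1(\R^n)$ is dense in $H^1(D)\oplus L^2(\R^n\setminus D)$. So the resolvents converge weakly in $L^2$, and then strongly by the energy identity. The Trotter--Kato theorem gives convergence of the semigroups in $L^2$, and $L^2$ is dense in $X$.

Multiplying a coefficient by a constant only changes the unit of time. Hence any finite product of the operators $S_t^{D,A}$ is a strong limit in $X$ of operators $\mathcal U:u_0\mapsto u(1)$ for problem \eqref{P}. Here $\A$ is admissible, has finitely many values and is piecewise constant in time. For such an $\A$ and $0<\rho\leq1/2$, the operator
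\[
(\mathcal Tf)(x)=(\mathcal Uf)(\rho x)
\]
is compact in $X$. This follows from Rellich's theorem, because $w(y/\rho)/w(y)\to0$ as $y\to\infty$.

Let $Q^\pm=\{x\in Q:\pm x_1>0\}$, and let $d(f)$ be the mean value of $f$ on $Q^+$ minus its mean value on $Q^-$. The set
\[
\mathcal B=\{f\in X:\ |d(f)|=1,\ \|f\|_X\leq1\}
\]
is weakly compact. It contains functions from $C_0^\infty$, since $\|\mathbf 1_{Q^+}\|_X<1$. We claim that for each $f\in\mathcal B$ one of the operators $\mathcal T$ satisfies
\begin{equation}\label{step}
\|\mathcal Tf\|_X<|d(\mathcal Tf)|,\qquad\rho^n|d(\mathcal Tf)|^q>2 .
\end{equation}

Average $f$ over $Q^-$ and $Q^+$, obtaining the values $a$ and $a+e$ with $|e|=1$. Let $R$ be large, and put $\rho^n=cR^{-r}$ with $c$ from Lemma \ref{l:amp}. By Lemmas \ref{l:amp} and \ref{l:swap}, we can reach a function $g$ equal to $a$ on $\rho Q^-$, to $a+Re$ on $\rho Q^+$, and to a constant $b$ on $Q\setminus\rho Q$. Outside $Q$ we have $g=f$. Since the norm in $L^2(Q)$ does not increase, $|a|,|b|\leq2$. Also $w(y/\rho)\leq e^{-(1/\rho-1)/2}w(y)$ for $y\notin Q$. Consequently, as $R\to\infty$,
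\[
|d(g(\rho\,\cdot))|=R,\qquad R^{-1}\|g(\rho\,\cdot)\|_X\to2^{-1/2},\qquad\rho^nR^q\to\infty .
\]
Fixing a large $R$ and approximating $g$ by $\mathcal Uf$, we obtain \eqref{step}.

Since $\mathcal T$ is compact, \eqref{step} persists in a weak neighbourhood of $f$ in $\mathcal B$. So \emph{finitely many} pairs $(\A,\rho)$ serve for all $f\in\mathcal B$. This is what keeps the ellipticity uniform in the iteration.

Start from $u_0=f_0\in\mathcal B\cap C_0^\infty$, with $t_0=0$ and $l_0=M_0=1$. Given $f_k\in\mathcal B$, choose from the finite family a pair $(\A_k,\rho_k)$ whose operator $\mathcal T_k$ satisfies \eqref{step} at $f_k$. Put $d_k=|d(\mathcal T_kf_k)|$ and
\[
f_{k+1}=\mathcal T_kf_k/d_k\in\mathcal B,\quad M_{k+1}=d_kM_k,\quad l_{k+1}=\rho_kl_k,\quad t_{k+1}=t_k+l_k^2 .
\]
For $t_k<t<t_{k+1}$ define $\A(x,t)=\A_k(x/l_k,(t-t_k)/l_k^2)$. This coefficient is admissible and has finitely many values. The times $t_k$ are bounded, and $u(x,t_k)=M_kf_k(x/l_k)$. Therefore
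\[
\int_{l_kQ}|u(x,t_k)|^qdx\geq c\,M_k^ql_k^n\geq c\,2^k .
\]
A change of the unit of time brings $\lim t_k$ into $(0,1)$. After that instant we continue $\A$ by any element of $\K$.
\end{proof}

\begin{remark}
The ratio $\sup\sigma/\inf\sigma$ in our examples is finite, but depends on $\K$ and $q$. It cannot be prescribed, since systems close enough to the Laplacian have continuous solutions (see \cite{koshelev}). Theorems \ref{t:ell} and \ref{t:par} make no assertion about integrability with the critical exponent itself.
\end{remark}

\section{Bounded solutions}\label{sec:dg}

\begin{definition}
The set $\K$ is \emph{triangular} if there is an invertible matrix $P$ such that all the matrices $P^tA^{hk}P$, $A\in\K$, are lower triangular. It is \emph{orthogonally triangular} if $P$ can be taken orthogonal.
\end{definition}

\begin{theorem}\label{t:dg}
Let $n\geq3$. The solutions of \eqref{E} are locally bounded for every admissible $\A$ if and only if $\K$ is triangular.

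Let $n\geq2$. The solutions of \eqref{P} are locally bounded in $\R^n\times(0,1)$ for every admissible $\A$ if and only if $\K$ is orthogonally triangular.

In both cases the solutions are then locally H\"older continuous.
\end{theorem}

\begin{proof}
\textit{Sufficiency.} This part is classical. After the substitution $u=Pv$, each component $v_\alpha$ solves a real scalar equation with right-hand side $\dive f$, where $|f|\leq C\sum_{\beta<\alpha}|\nabla v_\beta|$. Let $D_R$ denote concentric balls and $s=n-2$ in the elliptic case. Let $D_R$ denote parabolic cylinders and $s=n$ in the parabolic case. Comparing $v_\alpha$ with a solution of the homogeneous equation, to which the De Giorgi--Nash theorem applies, we get
\[
\int_{D_r}|\nabla v_\alpha|^2\leq C(r/R)^{s+\delta}\int_{D_R}|\nabla v_\alpha|^2+C\int_{D_R}|f|^2\qquad(r<R)
\]
for some $\delta>0$. Campanato's iteration \cite[Chapter III]{giaq} and induction on $\alpha$ give $\int_{D_r}|\nabla v|^2\leq Cr^{s+\delta'}$ locally, with $\delta'>0$. H\"older continuity follows from Poincar\'e's inequality for solutions and Campanato's criterion.

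\textit{Necessity.} Apply the decomposition \eqref{tri} to $\K$, and then to its blocks, as long as possible. If $\K$ is not triangular, one of the final blocks has size at least $2$ and is not reducible. Its exponent $p_1$ is finite by Corollary \ref{c:int}. The proof of Theorem \ref{t:ell} gives an unbounded solution for this block, and Remark \ref{r:lift} gives one for $\K$. The parabolic case is the same, with orthogonal decompositions and Theorem \ref{t:par}.
\end{proof}

\section{Equations with complex coefficients}\label{sec:complex}

Let $\K$ now be a compact set of complex $n\times n$ matrices with $\Re\lan A\xi,\xi\ran>0$ for $\xi\in\C^n\setminus\{0\}$. We regard a complex equation as a real system with $m=2$. In this case both exponents are algebraic.

\begin{lemma}\label{l:cx}
Let $p>2$. The set $\K$ is $p$-monotone if and only if there is $\theta\in\R$ such that
\begin{equation}\label{pell}
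\Re\big(e^{i\theta}\lan A\xi,\xi+(p-2)\Re\xi\ran\big)>0\qquad(A\in\K,\ \xi\in\C^n\setminus\{0\}).
\end{equation}
It is $p$-dissipative if and only if \eqref{pell} holds with $\theta=0$.
\end{lemma}

\begin{proof}
If $\Phi$ satisfies \eqref{strict}, so does $e^{-i\alpha}\Phi(e^{i\alpha}u)$ for each real $\alpha$. So does the average of these maps over $\alpha$. This average has the form $c|u|^{p-2}u$ with $c\in\C\setminus\{0\}$, and we may take $c=e^{-i\theta}$. For this map, \eqref{strict} is \eqref{pell}. If $\Phi$ is a gradient, the average is the gradient of a convex function, and $c>0$.
\end{proof}

For $\theta=0$, condition \eqref{pell} is the $p$-ellipticity of \cite{cd1}. Thus Theorem \ref{t:ell} shows that, for any $\K$, the exponent of \cite{dp} can be improved only by multiplying the equation by a complex constant.

\begin{theorem}\label{t:cm}
Let $n\geq2$, $1<p<\infty$, and let $A$ be a constant complex matrix with $\Re\lan A\xi,\xi\ran>0$ for $\xi\neq0$. Denote by $\mathcal U_\sigma(t,s)$ the evolution operators of
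\[
\partial_tu=\dive(\sigma(x,t)A\nabla u).
\]
We have $\sup_{0\leq s<t\leq1}\|\mathcal U_\sigma(t,s)\|_{L^p\to L^p}<\infty$ for every positive $\sigma$ with $\sigma,1/\sigma\in L^\infty$ if and only if
\begin{equation}\label{weak}
\Re\lan A\xi,\xi+(p-2)\Re\xi\ran\geq0\qquad(\xi\in\C^n).
\end{equation}
If $\Im A$ is symmetric, \eqref{weak} is equivalent to \eqref{cm}.
\end{theorem}

\begin{proof}
If $\eta=\xi+(p-2)\Re\xi$, then $\xi=\eta+(p'-2)\Re\eta$, where $p'=p/(p-1)$. So \eqref{weak} is unchanged when $(A,p)$ is replaced by $(A^*,p')$. The same is true of the bound for $\mathcal U_\sigma$, by duality and reversal of time. As the case $p=2$ is clear, we may assume that $p>2$.

The left-hand side of \eqref{weak} is affine in $p$ and positive for $p=2$. By Lemma \ref{l:cx}, condition \eqref{weak} therefore means that $p\leq p_0(\{A\})$.

\textit{Sufficiency.} For $2<r<p$, inequality \eqref{entropy} holds with $F=|u|^r$. Letting $r\to p$ for data in $C_0^\infty$, we see that the operators $\mathcal U_\sigma(t,s)$ are contractions in $L^p$.

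\textit{Necessity.} If $p>p_0$, Theorem \ref{t:par} gives a solution with data in $C_0^\infty$ whose $L^p$ norm is unbounded.

Finally, if $\Im A$ is symmetric and $\xi=X+iY$, the left-hand side of \eqref{weak} equals
\[
(p-1)\lan\Re AX,X\ran+\lan\Re AY,Y\ran-(p-2)\lan\Im AX,Y\ran .
\]
Its nonnegativity is equivalent to \eqref{cm} by \cite[Remark 1]{cm}.
\end{proof}

\begin{example}
Let $0<\omega<\pi/2$. For $A=e^{i\omega}I$, condition \eqref{cm} reads $|1-2/p|\leq\cos\omega$. Hence, for $p>2$, the equation $\partial_tu=e^{i\omega}\dive(\sigma\nabla u)$ with real $\sigma$ can blow up in $L^p$ exactly when
\[
p>\frac1{\sin^2(\omega/2)} .
\]
In particular Nash's theorem fails, in the plane already, for every $\omega>0$. Here $p_1=\infty$, so the two exponents $p_0$ and $p_1$ may differ.
\end{example}

We end with coefficients independent of time. Suppose that $\A$ is bounded and uniformly elliptic, that $\Im\A$ is symmetric, and that \eqref{cm} holds for some $p>2$. Then $\A$ is $r$-elliptic for $2\leq r<p$. By \cite{dp,egert}, the solutions belong to $L^q_{loc}$ and the semigroup acts on $L^q$ for $2\leq q<np/(n-2)$. This range is sharp.

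\begin{theorem}\label{t:sg}
Let $n\geq3$, $p>2$ and $np/(n-2)<q<\infty$. There is a function $a:\R^n\to\C$ with finitely many values and positive real part, such that $\A=aI$ satisfies \eqref{cm} and

{\rm(i)} the equation $\dive(a\nabla u)=0$ has a solution in $H^1(B_1)\setminus L^q_{loc}(B_1)$;

{\rm(ii)} the semigroup generated by $\dive(a\nabla)$ in $L^2(\R^n)$ does not extend to a $C_0$-semigroup on $L^q(\R^n)$.
\end{theorem}

\begin{proof}
Let $\cos\omega=1-2/p$ and $\K=\{e^{i\omega}I,e^{-i\omega}I\}$. By Lemma \ref{l:cx}, this set is $r$-monotone if and only if both numbers $\cos(\theta\pm\omega)$ exceed $1-2/r$ for some $\theta$. The best choice is $\theta=0$, so $p_1=p$. Fix $s$ with $np/(n-2)<s<q$. The proof of Theorem \ref{t:ell} gives $a$ and a solution $u\in H^1(B_1)$ which is not in $L^s$ near the origin. This proves (i).

Let $\mathcal L=-\dive(a\nabla)$, and suppose that $e^{-t\mathcal L}$ is bounded on $L^q$ uniformly for $t\leq1$. Nash's argument, applied to the adjoint semigroup, then gives $\|e^{-t\mathcal L}\|_{L^2\to L^q}\leq Ct^{-n/4}$ for $t\leq1$. We also use Gaffney's estimates: the operators $e^{-t\mathcal L}$ and $\sqrt t\,e^{-t\mathcal L}\dive$ map $L^2(E)$ to $L^2(E')$ with norms at most $C\exp(-c\operatorname{dist}(E,E')^2/t)$. Both facts can be found in \cite{auscher}.

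Put $v=\eta u$, where $\eta\in C_0^\infty(B_1)$ and $\eta=1$ on $B_{1/2}$. Then $\mathcal Lv=f_0+\dive f$, where $f_0,f\in L^2$ vanish on $B_{1/2}$. Hence, for $t\leq1$,
\[
\|e^{-t\mathcal L}\mathcal Lv\|_{L^2(B_{1/4})}\leq Ce^{-c/t},\qquad\|e^{-t\mathcal L}\mathcal Lv\|_{L^q}\leq Ct^{-n/4-1/2}.
\]
By H\"older's inequality, $e^{-t\mathcal L}\mathcal Lv$ is bounded in $L^s(B_{1/4})$. Since
\[
v=e^{-\mathcal L}v+\int_0^1e^{-t\mathcal L}\mathcal Lv\,dt,
\]
we get $u\in L^s(B_{1/4})$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{aa} G. Alberti, L. Ambrosio, A geometrical approach to monotone functions in $\R^n$, Math. Z. 230 (1999).

\bibitem{auscher} P. Auscher, On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\R^n$ and related estimates, Mem. Amer. Math. Soc. 186 (2007).

\bibitem{cs} M. Camar-Eddine, P. Seppecher, Closure of the set of diffusion functionals with respect to the Mosco-convergence, Math. Models Methods Appl. Sci. 12 (2002).

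\bibitem{cd1} A. Carbonaro, O. Dragi\v cevi\'c, Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients, J. Eur. Math. Soc. 22 (2020).

\bibitem{cd2} A. Carbonaro, O. Dragi\v cevi\'c, Bilinear embedding for divergence-form operators with complex coefficients on irregular domains, arXiv:1905.01374.

\bibitem{cm} A. Cialdea, V. Maz'ya, Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients, J. Math. Pures Appl. 84 (2005).

\bibitem{cmbook} A. Cialdea, V. Maz'ya, Semi-bounded Differential Operators, Contractive Semigroups and Beyond, Birkh\"auser, 2014.

\bibitem{dg1} E. De Giorgi, Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari, Mem. Accad. Sci. Torino 3 (1957).

\bibitem{dg2} E. De Giorgi, Un esempio di estremali discontinue per un problema variazionale di tipo ellittico, Boll. Un. Mat. Ital. (4) 1 (1968).

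\bibitem{dlp} M. Dindo\v s, J. Li, J. Pipher, The $p$-ellipticity condition for second order elliptic systems and applications to the Lam\'e and homogenization problems, J. Differential Equations 302 (2021).

\bibitem{dp} M. Dindo\v s, J. Pipher, Regularity theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem, Adv. Math. 341 (2019).

\bibitem{egert} M. Egert, On $p$-elliptic divergence form operators and holomorphic semigroups, J. Evol. Equ. 20 (2020).

\bibitem{fl} M. Feinberg, R. Lavine, Thermodynamics based on the Hahn--Banach theorem: the Clausius inequality, Arch. Rational Mech. Anal. 82 (1983).

\bibitem{frehse} J. Frehse, An irregular complex valued solution to a scalar uniformly elliptic equation, Calc. Var. Partial Differential Equations 33 (2008).

\bibitem{giaq} M. Giaquinta, Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems, Princeton University Press, 1983.

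\bibitem{heinonen} J. Heinonen, Lectures on Analysis on Metric Spaces, Springer, 2001.

\bibitem{hmm} S. Hofmann, S. Mayboroda, A. McIntosh, Second order elliptic operators with complex bounded measurable coefficients in $L^p$, Sobolev and Hardy spaces, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{koshelev} A. Koshelev, Regularity Problem for Quasilinear Elliptic and Parabolic Systems, Lecture Notes in Math. 1614, Springer, 1995.

\bibitem{kovalev} L. V. Kovalev, Quasiconformal geometry of monotone mappings, J. London Math. Soc. 75 (2007).

\bibitem{km} G. Kresin, V. Maz'ya, Maximum Principles and Sharp Constants for Solutions of Elliptic and Parabolic Systems, Amer. Math. Soc., 2012.

\bibitem{ly} E. H. Lieb, J. Yngvason, The physics and mathematics of the second law of thermodynamics, Phys. Rep. 310 (1999).

\bibitem{mnp} V. Maz'ya, S. Nazarov, B. Plamenevskii, Absence of De Giorgi-type theorems for strongly elliptic equations with complex coefficients, J. Soviet Math. 28 (1985).

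\bibitem{mp} E. G. Mishchenko, P. F. Pshenichka, Reversible temperature exchange upon thermal contact, Amer. J. Phys. 85 (2017).

\bibitem{mooney} C. Mooney, Singularities of complex-valued solutions to linear parabolic equations, arXiv preprint, 2018.

\bibitem{moser} J. Moser, A new proof of De Giorgi's theorem concerning the regularity problem for elliptic differential equations, Comm. Pure Appl. Math. 13 (1960).

\bibitem{nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958).

\bibitem{ouhabaz} E. M. Ouhabaz, Analysis of Heat Equations on Domains, Princeton University Press, 2005.

\end{thebibliography}
\end{document}
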